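\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KOt}{\mathrm{KO}^{\mathrm{top}}}
\newcommand{\RO}{\mathrm{RO}}
\newcommand{\rK}{\widetilde{\mathrm{K}}_0}
\newcommand{\hyp}{\mathcal{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SLc}{\mathrm{SL}^{\mathrm{c}}}
\newcommand{\Pic}{\operatorname{Pic}}
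\newcommand{\loc}{_{(\ell)}}

\begin{document}

\title{The motivic $J$-group of a smooth complex variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F42; Secondary 19G38, 19L20, 55Q50}

\begin{abstract}
We determine when two vector bundles over a smooth complex variety $X$ have equivalent Thom spectra in the motivic stable homotopy category of $X$. The answer is given by the Adams operations on the Grothendieck--Witt ring of $X$. The main steps are an Adams relation for quadratic bundles, which need not be locally split, and a computation of the cannibalistic classes in hermitian $\mathrm{K}$-theory. In particular, over a cellular variety the motivic and the topological $J$-homomorphisms have the same kernel.
\end{abstract}

\maketitle

\section{Introduction}

The group of vector bundles over a finite complex, taken up to stable fibre homotopy equivalence, was computed by J.\,F.~Adams \cite{Ad} subject to his conjecture, which was then proved by D.~Quillen \cite{Qu71}, D.~Sullivan \cite{Su74}, and J.~Becker and D.~Gottlieb \cite{BG75}. The computation has two halves. The Adams conjecture supplies relations, and the cannibalistic classes of R.~Bott show that there are no others.

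The same question makes sense for a smooth variety $X$. Thom spectra define a homomorphism $\Th\colon \mathrm{K}_0(X)\to\Pic\SH(X)$, and the \textit{motivic $J$-group} $J(X)$ is the image of the subgroup $\rK(X)$ of classes of rank zero. The kernel consists of the virtual bundles that have a Thom isomorphism in every motivic cohomology theory. Some relations are known. A bundle and its dual have equivalent Thom spectra, see \cite{Ro10} and \cite[Lemma~4.1]{An20}. A.~Ananyevskiy, E.~Elmanto, O.~R\"ondigs and M.~Yakerson \cite{AERY} proved the motivic Adams conjecture: in characteristic zero the class $r^N(\psi^r-1)x$ lies in the kernel for $N\gg0$. These relations do not generate the kernel (Remark~\ref{rem:spheres}). We compute it for every smooth variety over $\C$.

Let $\hyp\colon \mathrm{K}_0(X)\to\GW(X)$ be the hyperbolic map to the Grothendieck--Witt ring. Put $r_2=3$, and for an odd prime $\ell$ choose an odd positive integer $r_\ell$ that generates $(\Z/\ell^2)^\times$.

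\begin{theorem}[Theorem~\ref{thm:main}]
Let $X$ be a smooth complex variety and $x\in\rK(X)$. Then $\Th(x)\simeq\one_X$ in $\SH(X)$ if and only if
\[
\hyp(x)\in(\psi^{r_\ell}-1)\,\GW(X)\loc\quad\text{for every prime }\ell.
\]
\end{theorem}

\noindent At odd primes one could deduce this from \cite{AERY} by adapting the argument of Adams. The difficulty is at the prime $2$. There the class $\hyp(x)$ is written as $(\psi^3-1)y$ with an element $y$ that need not be hyperbolic, even at the generic point of $X$. So we need a counterpart of the \textit{real} Adams conjecture.

\begin{theorem}[Theorem~\ref{thm:adams}]
Let $r$ be an odd positive integer prime to $\ell$ and $x\in\rK(X)$. Suppose that $\hyp(x)\in(\psi^r-1)\GW(X)\loc$. Then $\Th(x)$ is $\ell$-locally equivalent to $\one_X$.
\end{theorem}

\noindent The role of the sphere bundle of a quadratic bundle $(V,q)$ is played by the affine quadric $\{q=1\}$. As in \cite{BG75} and \cite{AERY}, we reduce the structure group to the normalizer of a maximal torus. In topology one then raises the coordinates to the $r$-th power and divides by the length of the resulting vector. The last step is not algebraic. We replace it by a zigzag of morphisms whose backward arrow is a fibrewise $\A^1$-equivalence. A trace argument then cancels the quadric and leaves a trivialization of $\Th(x)$.

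For the converse we build a Thom class in hermitian $\mathrm{K}$-theory out of a half-spin representation, and we follow its cannibalistic class through two filtrations: the powers of the fundamental ideal at the generic point, and the codimension of the support.

\begin{corollary}[Corollaries~\ref{cor:structure} and~\ref{cor:cellular}]
Let $X$ be a smooth complex variety.
\begin{enumerate}
\item The group $J(X)$ is the direct sum of the image of $\hyp\colon\rK(X)\to\GW(X)_{(2)}/(\psi^3-1)$ and the groups $\rK(X)\loc/(\psi^{r_\ell}-1)$ for the odd primes $\ell\le\dim X+1$.
\item Suppose that $X$ is cellular. Then two vector bundles of the same rank have equivalent motivic Thom spectra if and only if their sphere bundles over $X(\C)$ are stably fibre homotopy equivalent.
\end{enumerate}
\end{corollary}

Section~\ref{sec:degree} reduces the problem to one prime at a time and sets up the trace arguments. In Section~\ref{sec:quadrics} we collect the facts on quadratic bundles that we need. The Adams relation is proved in Section~\ref{sec:adams}, and the cannibalistic classes are studied in Section~\ref{sec:cannibal}. The last section contains the construction of the Thom class, the main theorem and its consequences.

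The ground field is always $\C$; other fields are not treated here. Varieties are separated and connected, and torsors are taken in the \'etale topology. We use the following notation.

\medskip
\begin{tabular}{l|l}
$X$ & a smooth complex variety\\
$\SH(X)$, $\one_X$ & the motivic stable homotopy category of $X$ and its unit\\
$Y_+$ & the suspension spectrum of a smooth $X$-scheme $Y$\\
$\T$ & the Thom space $\A^1/(\A^1-0)$\\
$\ell$, $(-)\loc$ & a prime number and the localization at it\\
$\KO$, $\KOt$ & hermitian $\mathrm{K}$-theory and real topological $\mathrm{K}$-theory
\end{tabular}

\section{Degrees and traces}\label{sec:degree}

We use two standard facts. The pullbacks to the residue fields of all points of $X$ are jointly conservative on $\SH(X)$ \cite[Proposition~B.3]{BH21}. For a field $L\supseteq\C$ the endomorphism ring of $\one_L$ is $\GW(L)$ \cite{Mo12}; since $-1$ is a square in $L$, its elements of rank zero are nilpotent.

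\begin{remark}\label{rem:affine}
By the Jouanolou--Thomason trick there is a torsor $\widetilde X\to X$ under a vector bundle with $\widetilde X$ affine. The pullback along it is fully faithful on $\SH$ and bijective on $\mathrm{K}_0$ and $\GW$. Hence in our theorems we may assume that $X$ is affine.
\end{remark}

\begin{definition}
Let $x\in\rK(X)$ and let $\sigma\colon\one_X\to\Th(x)$ be a morphism. By the Thom isomorphism in motivic cohomology, $\sigma$ defines an element $\deg\sigma\in H^{0,0}(X,\Z)=\Z$, its \textit{degree}. It is equal to the rank of the pullback of $\sigma$ to any point, and to the topological degree of the Betti realization at any closed point.

We write $N_\ell(X)\subseteq\rK(X)$ for the subgroup of those $x$ for which $\Th(x)\loc\simeq(\one_X)\loc$.
\end{definition}

\begin{lemma}\label{lem:degree}
Let $x\in\rK(X)$.
\begin{enumerate}
\item One has $x\in N_\ell(X)$ if and only if there is a morphism $\one_X\to\Th(x)$ of degree prime to $\ell$.
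\item One has $\Th(x)\simeq\one_X$ if and only if $x\in N_\ell(X)$ for all $\ell$.
\item An endomorphism of $(\one_X)\loc$ of degree zero is nilpotent.
\end{enumerate}
\end{lemma}
\begin{proof}
By the two facts above, a morphism $\one_X\to\Th(x)$ is an equivalence exactly when its degree is $\pm1$, and it is an $\ell$-local equivalence exactly when its degree is prime to $\ell$. Since $\one_X$ is compact, (1) follows. The degrees of all the morphisms $\one_X\to\Th(x)$ form an ideal of $\Z$. This ideal contains $1$ if it lies in no $\ell\Z$, which gives (2). For (3), the telescope of such an endomorphism vanishes at every point. Hence it vanishes, and we conclude by compactness.
\end{proof}

\begin{lemma}\label{lem:saturated}
If $mx\in N_\ell(X)$ for an integer $m$ prime to $\ell$, then $x\in N_\ell(X)$.
\end{lemma}
\begin{proof}
For a nonempty open $U\subseteq X$ let $\mathcal P(U)$ be the Picard $\infty$-groupoid of pairs $(\mathcal L,o)$, where $\mathcal L$ is an invertible $\ell$-local spectrum over $U$ and $o$ is a trivialization of the $\mathrm H\Z\loc$-module $\mathrm H\Z\loc\otimes\mathcal L$. These satisfy Zariski descent. As $H^{j,0}(U,\Z)=0$ for $j<0$, the automorphism space $\mathcal G(U)$ of the trivial pair is the space of endomorphisms of $(\one_U)\loc$ of degree one. Its higher homotopy groups are $\Z\loc$-modules. By Lemma~\ref{lem:degree}(3) the group $\pi_0\mathcal G(U)$ is $1+\mathfrak n$ for a nil ideal $\mathfrak n$ of a $\Z\loc$-algebra. So $m$ is invertible on the infinite loop space $B\mathcal G(U)$.

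Write $x=E-F$ and choose a finite open cover $X=\bigcup_a U_a$ trivializing $E$ and $F$. The pairs that are trivial on each $U_a$ form a union of components of $\mathcal P(X)$. This union is the limit of the spaces $B\mathcal G(\bigcap_{a\in I}U_a)$ over the nonempty sets $I$ of indices, so $m$ is invertible on it. It contains $\Th(x)\loc$ with its Thom isomorphism. The $m$-th power of this pair is trivial, because an $\ell$-local trivialization of $\Th(mx)$ can be divided by its degree. Hence the pair itself is trivial.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $M\in\SH(X)$ be dualizable and let $f\colon M\to M\otimes\Th(x)$ be a morphism, where $x\in\rK(X)$. Suppose that the Lefschetz number of the Betti realization of $f$ at a closed point is prime to $\ell$. Then $x\in N_\ell(X)$.
\end{lemma}
\begin{proof}
The trace of $f$ is a morphism
\[
\one_X\to M^\vee\otimes M\xrightarrow{1\otimes f}M^\vee\otimes M\otimes\Th(x)\to\Th(x).
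\]
Pullback and Betti realization are symmetric monoidal, so its degree is the Lefschetz number. Apply Lemma~\ref{lem:degree}.
\end{proof}

\begin{remark}\label{rem:dualizable}
Suppose that $Y$ is the complement of a relative strict normal crossings divisor in a smooth projective $X$-scheme. Then $Y_+$ is dualizable in $\SH(X)$. This follows from Atiyah duality and homotopy purity by induction on the number of components of the divisor.
\end{remark}

\begin{lemma}[{cf. \cite{BG75}, \cite{AERY}}]\label{lem:descent}
Let $G$ be a connected reductive group with a maximal torus $T$ and Weyl group $W$. Let $N$ be the preimage of a Sylow $\ell$-subgroup $W_\ell\subseteq W$ in the normalizer of $T$. Let $P$ be a $G$-torsor over $X$ and $\pi\colon Y=P/N\to X$ be the projection. If $x\in\rK(X)$ and $\pi^*x\in N_\ell(Y)$, then $x\in N_\ell(X)$.
\end{lemma}
\begin{proof}
By equivariant resolution of singularities, $G/N$ has a smooth projective $G$-equivariant compactification whose boundary has strict normal crossings. The boundary components are $G$-stable because $G$ is connected. Twisting by $P$ and using Remark~\ref{rem:dualizable}, we see that $Y_+$ is dualizable.

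Take $\sigma\colon\one_Y\to\pi^*\Th(x)$ of degree prime to $\ell$. It induces a morphism $\pi_\sharp\sigma\colon Y_+\to Y_+\otimes\Th(x)$, which acts on the homology of a fibre as multiplication by $\deg\sigma$. Its Lefschetz number is $\deg\sigma\cdot\chi(G/N)=\deg\sigma\cdot[W:W_\ell]$, and Lemma~\ref{lem:trace} applies.
\end{proof}

\section{Quadratic bundles and affine quadrics}\label{sec:quadrics}

A \textit{quadratic bundle} is a vector bundle $V$ with a nondegenerate quadratic form $q$. For a vector bundle $E$ we write $\hyp(E)$ for $E\oplus E^\vee$ with the form $(e,\varphi)\mapsto\varphi(e)$. The Grothendieck--Witt ring $\GW(X)$ is the group $\KO^{0,0}(X)$ for an $(8,4)$-periodic motivic ring spectrum $\KO$, see \cite{Ho05,PW}. If $X$ is affine, it is the group completion of the monoid of quadratic bundles.

Exterior powers make $\GW(X)$ a $\lambda$-ring \cite{Zi15,FH}. We need the following result of J.~Fasel and O.~Haution \cite{FH}: \textit{for odd $r$, the Adams operation $\psi^r$ on $\GW(-)[1/r]$ is induced by an endomorphism of the spectrum $\KO[1/r]$.}

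\begin{remark}\label{rem:characters}
For a reductive group $G$, not necessarily connected, let $\RO(G)$ be the Grothendieck--Witt ring of its representations. An orthogonal representation over $\C$ is determined up to isometry by the underlying representation. So $\RO(G)$ is a $\lambda$-subring of the representation ring $\mathrm R(G)$, and identities in it can be checked on characters. A $G$-torsor over $X$ defines a homomorphism of $\lambda$-rings $\RO(G)\to\GW(X)$. Taking $G=\mathrm{GL}_n$ we get $\psi^r\hyp=\hyp\psi^r$.
\end{remark}

\begin{definition}
For a quadratic bundle $(V,q)$ over $X$ let $Q(V)\subseteq V$ be the smooth affine quadric $\{q=1\}$, and put
\[
M(V)=\operatorname{cofib}\bigl(Q(V)_+\to\one_X\bigr)\in\SH(X).
\]
This spectrum is dualizable by Remark~\ref{rem:dualizable}.
\end{definition}

Over a field such objects were studied by P.~Hu \cite{Hu05} and T.~Bachmann \cite{Ba17}. The next lemma is a relative form of a standard property of them.

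\begin{lemma}\label{lem:hyperbolic}
For a quadratic bundle $V$ and a vector bundle $E$ over $X$ there is an equivalence $M(V\perp\hyp(E))\simeq M(V)\otimes\Th(E)$.
\end{lemma}
\begin{proof}
Put $Q'=\{(v,e,\varphi): q(v)+\varphi(e)=1\}$ and consider the projection $Q'\to E$. Its cofibre is $M(V\perp\hyp(E))$, because $E_+\simeq\one_X$. The open subset $U=\{e\ne0\}$ of $Q'$ is a torsor under a vector bundle over $E-0$. So the cofibre is also that of $Q'/U\to E/(E-0)$. The complement of $U$ is the smooth $X$-scheme $Q(V)\times_XE^\vee$, and $Q'\to E$ is transversal to the zero section. Homotopy purity identifies the last morphism with the projection $Q(V)_+\otimes\Th(E)\to\Th(E)$.
\end{proof}

\begin{remark}\label{rem:Q2i}
For $i\ge1$ let $Q_{2i}$ be the pointed variety $Q(\langle1\rangle\perp\hyp(\C^i))$. We use three facts about it.
\begin{enumerate}
\item There is an $\A^1$-equivalence $Q_{2i}\simeq\T^{\wedge i}$ \cite{ADF}.
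\item Every $\A^1$-homotopy class of maps from a smooth affine variety to $Q_{2i}$ is represented by a morphism of varieties \cite{AHW}.
\item The comparison map $\widetilde{\GW}(Q_{2i})\to\widetilde{\KO}{}^{\mathrm{top}}(S^{2i})$ is bijective. By (1), this is the case of a point of the comparison theorem \cite{Zi11}, which states that $\GW^j(Y)\cong(\KOt)^{2j}(Y(\C))$ for all $j$ and every smooth cellular variety $Y$.
\end{enumerate}
The comparison map commutes with exterior powers. The group in (3) is $\Z$, $\Z/2$, $\Z$, $0$ for $i\equiv0,1,2,3\pmod 4$ respectively. We fix a generator $\beta_i$ of it. For $4\mid i$ the multiplication by $\beta_i$ is, up to sign, the periodicity of $\KO$.
\end{remark}

\section{The Adams relation for quadratic bundles}\label{sec:adams}

Let $r$ be an odd positive integer and $n\ge1$. The orthogonal group $\mathrm O_2$ of the form $ab$ is generated by the maps $(a,b)\mapsto(ta,t^{-1}b)$ and the swap $(a,b)\mapsto(b,a)$. It has an endomorphism that sends $t$ to $t^r$ and fixes the swap. This induces an endomorphism $\phi_r$ of the wreath product $\Gamma=\mathrm O_2\wr\mathfrak S_n$. The group $\Gamma$ acts on $\C^{2n}$ preserving the form $\sum_ia_ib_i$.

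\begin{definition}
Let $P$ be a $\Gamma$-torsor over a smooth variety $Y$, and let $V$ be the associated quadratic bundle of rank $2n$. We denote by $V^{(r)}$ the quadratic bundle associated with $P$ and with the action of $\Gamma$ on $\C^{2n}$ through $\phi_r$.
\end{definition}

\begin{lemma}\label{lem:power}
There is a morphism $M(V)\to M(V^{(r)})$ in $\SH(Y)$ whose Betti realization at each closed point is a map of $2n$-dimensional spheres of degree $\pm r^n$.
\end{lemma}
\begin{proof}
Put $s_i=a_ib_i$ and $Q=\{\sum_is_i=1\}\subseteq\C^{2n}$. For $m\in\{1,r\}$ let
\[
Z_m=\Bigl\{(a,b,c)\in Q\times\C^n:\ \sum_ic_i^2s_i^m=1\Bigr\},
\]
where $\Gamma$ acts on $c$ through $\mathfrak S_n$. By the Euler identity in the variables $c_i$, the projection $Z_m\to Q$ is smooth. Consider the morphisms
\[
Q\xrightarrow{\ \iota\ }Z_1\xleftarrow{\ \mu\ }Z_r\xrightarrow{\ \kappa\ }Q
\]
given by
\begin{gather*}
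\iota(a,b)=(a,b,(1,\dots,1)),\qquad
\mu(a,b,c)=\bigl(a,b,(c_is_i^{(r-1)/2})_i\bigr),\\
\kappa(a,b,c)=\bigl((c_ia_i^r)_i,(c_ib_i^r)_i\bigr).
\end{gather*}
They are $\Gamma$-equivariant if $\Gamma$ acts on the last copy of $Q$ through $\phi_r$. Twisting by $P$ gives a diagram of smooth $Y$-schemes
\[
Q(V)\xrightarrow{\ \iota\ }Z_1(V)\xleftarrow{\ \mu\ }Z_r(V)\xrightarrow{\ \kappa\ }Q(V^{(r)}).
\]

We claim that $\mu$ induces an equivalence in $\SH(Q(V))$, and hence in $\SH(Y)$. It is a morphism of smooth $Q(V)$-schemes, so it suffices to check this over each point of $Q(V)$. Let $L$ be the residue field of the point. The coordinate $c$ ranges over an \'etale $L$-algebra $B$ of degree $n$. The functions $s_i$ define an element $s\in B$, and the fibre of $Z_m(V)$ is $\{\operatorname{Tr}_{B/L}(c^2s^m)=1\}$. Write $B=B'\times B''$, where $s$ is invertible in $B'$ and zero in $B''$. Each of the two fibres is the product of a quadric in $B'$ and the affine space $B''$. The morphism $\mu$ is an isomorphism on the first factor and zero on the second one, so it is an $\A^1$-equivalence. This proves the claim.

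Thus $\kappa\mu^{-1}\iota$ is a morphism $Q(V)_+\to Q(V^{(r)})_+$ over $\one_Y$, and we take the induced morphism of cofibres. Its degree can be computed on the untwisted diagram. The sphere $S=\{b=\bar a,\ \sum_i|a_i|^2=1\}$ is a deformation retract of $Q(\C)$, and the $s_i$ are nonnegative on it. Put $\gamma=(\sum_is_i^r)^{-1/2}$ and define a continuous map
\[
j\colon S\to Z_r(\C),\qquad j(a,b)=(a,b,(\gamma,\dots,\gamma)).
\]
Then $\mu j$ is homotopic to $\iota|_S$. Indeed, for $0\le t\le1$ the numbers $c_i=(1-t)\gamma s_i^{(r-1)/2}+t$ satisfy $\sum_ic_i^2s_i>0$, and we may divide them by the square root of this sum. So $\kappa\mu^{-1}\iota$ acts on homology in the same way as $\kappa j$. The latter is the self-map $(a_i)_i\mapsto(\gamma a_i^r)_i$ of $S$, which has degree $r^n$.
\end{proof}

\begin{theorem}\label{thm:adams}
Let $r$ be an odd positive integer prime to $\ell$ and $x\in\rK(X)$. Suppose that $\hyp(x)\in(\psi^r-1)\GW(X)\loc$. Then $x\in N_\ell(X)$.
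\end{theorem}
\begin{proof}
By Remark~\ref{rem:affine} and Lemma~\ref{lem:saturated} we may assume that $X$ is affine and that $\hyp(x)=(\psi^r-1)y$ with $y\in\GW(X)$. The operation $\psi^r$ fixes quadratic bundles of rank one, so we are free to add such bundles to $y$. Hence we may assume that $y$ is the class of a quadratic bundle $V$ of rank $2n\ge4$ whose determinant is the trivial quadratic bundle. Then $V$ is associated with an $\SO_{2n}$-torsor $P$.

Let $N\subseteq\SO_{2n}$ be the subgroup of Lemma~\ref{lem:descent} for the standard maximal torus. By that lemma we may replace $X$ with the smooth affine variety $P/N$. The structure group of $V$ is now reduced to $N\subseteq\Gamma$, so $V^{(r)}$ is defined.

We claim that $\psi^rV=V^{(r)}$ in $\GW(X)$. Let $g=(g_1,\dots,g_n;w)\in N$ with $g_i\in\mathrm O_2$ and $w\in\mathfrak S_n$. The order of $w$ is a power of $\ell$, so $w$ and $w^r$ have the same fixed points. Therefore
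\[
\operatorname{tr}(g^r)=\sum_{w(i)=i}\operatorname{tr}(g_i^r)=\sum_{w(i)=i}\operatorname{tr}\phi_r(g_i)=\operatorname{tr}\phi_r(g).
\]
In the middle equality we used that $r$ is odd: if $g_i$ is a reflection, then so are $g_i^r$ and $\phi_r(g_i)$. The claim follows by Remark~\ref{rem:characters}.

Write $x=E-F$ with vector bundles $E$ and $F$. Then $V^{(r)}+\hyp(F)=V+\hyp(E)$ in $\GW(X)$. Since $X$ is affine, the two sides become isometric after adding some quadratic bundle $D$. Adding also $D$ with the opposite form, we get
\[
V^{(r)}\perp\hyp(F\oplus D)\cong V\perp\hyp(E\oplus D).
\]
By Lemma~\ref{lem:hyperbolic} this gives $M(V^{(r)})\simeq M(V)\otimes\Th(x)$. Now Lemma~\ref{lem:power} provides a morphism $M(V)\to M(V)\otimes\Th(x)$ with Lefschetz number $\pm r^n$, and Lemma~\ref{lem:trace} finishes the proof.
\end{proof}

\section{Cannibalistic classes}\label{sec:cannibal}

In this section $r=r_\ell$, and $K$ is the function field of $X$.

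\begin{definition}
Let $I(K)\subseteq\GW(K)$ be the ideal of elements of rank zero. For $j\ge1$ let $A^j\subseteq\GW(X)$ be the preimage of $I(K)^j$. For $i\ge1$ let $F^i=F^i(X)\subseteq\GW(X)$ be the ideal of classes that vanish outside a closed subset of codimension at least $i$. Put $d=\dim X$. Since $K$ is a $C_d$-field, $I(K)^{d+1}=0$. We obtain a finite filtration by ideals
\begin{equation}\label{eq:filtration}
A(X):=A^2\supseteq A^3\supseteq\dots\supseteq A^{d+2}=F^1\supseteq F^2\supseteq\dots\supseteq F^{d+1}=0.
\end{equation}
A quadratic bundle of rank one over $X$ is trivial if it is generically trivial. So $A(X)$ consists of the classes of rank zero with trivial determinant.
\end{definition}

\begin{lemma}\label{lem:square}
The square of each term of \eqref{eq:filtration} is contained in the next term.
\end{lemma}
\begin{proof}
This is clear for the ideals $A^j$. Let $y\in F^i$ and $z\in F^1$. Lift $y$ to a class $\tilde y$ with support in a closed subset $Z$ of codimension at least $i$. The Grothendieck--Witt ring of a local ring of $X$ embeds in $\GW(K)$ \cite{Oj80}, so $z$ vanishes near each generic point of $Z$. Then $z\tilde y$ comes from a class supported on a nowhere dense closed subset of $Z$. Hence $zy\in F^{i+1}$.
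\end{proof}

It follows that the multiplicative group $1+A(X)\loc$ is a $\Z\loc$-module. It is filtered by \eqref{eq:filtration}, and $y\mapsto1+y$ identifies the graded pieces of $A(X)\loc$ with its graded pieces.

\begin{definition}[{cf. \cite[II]{Ad}}]\label{def:rho}
Let $\theta^r\in\RO(\SO_{2n})$ be the virtual representation whose character on the maximal torus is
\[
\prod_{i=1}^n\frac{t_i^{r/2}-t_i^{-r/2}}{t_i^{1/2}-t_i^{-1/2}}.
\]
This is a symmetric polynomial in the $t_i+t_i^{-1}$, so $\theta^r$ is a polynomial in the exterior powers of the standard representation. If $X$ is affine, every $y\in A(X)$ has the form $V-2n$, where $V$ is a quadratic bundle of rank $2n$ with trivial determinant. Its \textit{cannibalistic class} is
\[
\rho(y)=r^{-n}\theta^r(V)\in\GW(X)\loc.
\]
By Remark~\ref{rem:characters} this is well defined and satisfies
\[
\rho(y+y')=\rho(y)\rho(y'),\qquad\rho(\psi^ry)=\psi^r\rho(y).
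\]
It is natural in $X$, and it extends to all smooth varieties by Remark~\ref{rem:affine}.
\end{definition}

\begin{lemma}\label{lem:generic}
Let $j\ge2$ and $y\in A^j$. Then $2y\in F^1$ and $\rho(y)\in1+A^j\loc$. If $\ell=2$, then $\rho(y)\equiv1+y\pmod{A^{j+1}_{(2)}}$.
\end{lemma}
\begin{proof}
All the assertions concern only the image of $y$ in $\GW(K)$. We have $2I(K)=0$, because $-1$ is a square in $K$. This gives the first assertion, and also the second one for odd $\ell$.

Let $\ell=2$, so that $r=3$. The group $I(K)^j$ is generated by the products $\prod_{t=1}^j(1-\langle a_t\rangle)$. Such a product is the twist by a $\mu_2^j$-torsor of the element
\[
p=\prod_{t=1}^j(1-\chi_t)\in\RO(\mu_2^j),
\]
where the $\chi_t$ are the coordinate characters. Put $g_0=(-1,\dots,-1)$. The restriction of $p$ to the subgroup generated by any $g\ne g_0$ is zero. Its restriction to the subgroup generated by $g_0$ is $-2^{j-2}(2\varepsilon-2)$, where $\varepsilon$ is the sign character. The value of $\rho(2\varepsilon-2)$ at $g_0$ is $(-1+1-1)/3=-1/3$. Comparing characters, we find
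\[
\rho(p)=1+cp,\qquad c=\bigl((-3)^{2^{j-2}}-1\bigr)/2^j.
\]
The number $c$ is an odd integer, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:generators}
Let $i\ge1$ and $y\in F^i$. There are an open subset $U\subseteq X$ with complement of codimension greater than $i$, a torsor $\widetilde U\to U$ under a vector bundle, and finitely many morphisms $\varphi_\alpha\colon\widetilde U\to Q_{2i}$ such that
\[
y|_{\widetilde U}=\sum_\alpha\pm\,\varphi_\alpha^*\beta_i.
\]
Moreover, each summand belongs to $F^i(U)\subseteq\GW(U)=\GW(\widetilde U)$.
\end{lemma}
\begin{proof}
Lift $y$ to a class $\tilde y$ supported on a closed subset $Z$ of pure codimension $i$. We may remove closed subsets of larger codimension from $X$. So we assume that $Z$ is smooth and that its normal bundle is trivialized. By homotopy purity, $\tilde y$ is then an element of $\KO^{0,0}(Z_+\wedge\T^{\wedge i})=\GW^{-i}(Z)$.

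Let $L$ be the function field of a component of $Z$. If $4\mid i$, then $\GW^{-i}(L)=\GW(L)\beta_i$. Otherwise the shifted Witt group $\mathrm W^{-i}(L)$ vanishes, so the hyperbolic map $\mathrm K_0(L)\to\GW^{-i}(L)$ is onto. Then $\GW^{-i}(L)$ is generated by a class defined over $\C$, hence by $\beta_i$. In both cases, after shrinking $Z$ once more, the restriction of $\tilde y$ to each component $Z'$ of $Z$ is a sum of terms $\pm\langle a\rangle\beta_i$ with $a$ an invertible function on $Z'$. Let $U$ be the part of $X$ that remains.

The image of $\langle a\rangle\beta_i$ in $\GW(U)$ lies in $F^i(U)$. It is the pullback of $\beta_i$ along the composite
\[
U\to U/(U-Z')\simeq Z'_+\wedge\T^{\wedge i}\to\T^{\wedge i},
\]
where one vector of the normal frame has been rescaled by $a$. Take $\widetilde U$ affine as in Remark~\ref{rem:affine}. By Remark~\ref{rem:Q2i} this composite is represented by a morphism $\widetilde U\to Q_{2i}$.
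\end{proof}

\begin{lemma}\label{lem:scalars}
Let $i\ge1$. There is $c_i\in\Z\loc$ such that for all $y\in F^i$ one has
\[
\psi^ry\equiv r^iy,\qquad\rho(y)\equiv1+c_iy\pmod{F^{i+1}\loc}.
\]
If $\ell-1$ divides $i$, then $c_i$ can be taken to be a unit.
\end{lemma}
\begin{proof}
By Remark~\ref{rem:Q2i}(3) the operations on $Q_{2i}$ can be computed in $\KOt(S^{2i})$. There $\psi^r\beta_i=r^i\beta_i$ and $\rho(\beta_i)=1+c_i\beta_i$. The numbers $c_i$ are given by \cite[II, Theorem~5.18]{Ad}. For even $i$ one has
\[
c_i=(r^i-1)\frac{B_i}{2i},
\]
where $B_i$ is the Bernoulli number. For $i\equiv1\pmod4$ and $r=3$ one has $c_i=1$. In the remaining cases $\beta_i$ is $\ell$-locally zero, and we put $c_i=1$.

Let $i$ be even and divisible by $\ell-1$. Then $v_\ell(B_i)=-1$ by the von Staudt--Clausen theorem. Also $v_\ell(r^i-1)$ equals $1+v_\ell(i)$ for odd $\ell$, and it equals $2+v_2(i)$ for $\ell=2$. So $c_i$ is a unit.

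Now apply Lemma~\ref{lem:generators} to $y$. By naturality and Lemma~\ref{lem:square},
\[
\psi^ry|_U=r^iy|_U,\qquad
\rho(y)|_U=\prod_\alpha(1+c_i\varphi_\alpha^*\beta_i)^{\pm1}\equiv1+c_iy|_U\pmod{F^{i+1}(U)\loc}.
\]
The complement of $U$ has codimension greater than $i$. So a class on $X$ lies in $F^{i+1}(X)$ as soon as its restriction lies in $F^{i+1}(U)$.
\end{proof}

\begin{theorem}\label{thm:cannibal}
Let $y\in A(X)$. Suppose that $\rho(y)=u/\psi^ru$ for a unit $u\in\GW(X)\loc$. Then $y\in(\psi^r-1)A(X)\loc$.
\end{theorem}
\begin{proof}
We may multiply $u$ by any unit fixed by $\psi^r$. Dividing by the rank, we get $u\in1+A^1\loc$. For odd $\ell$ we have $A^1\loc=A(X)\loc$. For $\ell=2$ there is a quadratic bundle $L$ of rank one such that $u\equiv L$ modulo $A(X)_{(2)}$, and we replace $u$ with $uL$. So we may assume that $u\in1+A(X)\loc$.

By Lemmas~\ref{lem:generic} and~\ref{lem:scalars}, $\rho$ is a morphism of finitely filtered two-term complexes
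\[
\Bigl[A(X)\loc\xrightarrow{\psi^r-1}A(X)\loc\Bigr]\longrightarrow
\Bigl[1+A(X)\loc\xrightarrow{v\mapsto\psi^rv/v}1+A(X)\loc\Bigr].
\]
We check that it is a quasi-isomorphism on each graded piece. The pieces $A^j/A^{j+1}$ vanish at odd $\ell$, and for $\ell=2$ the map is the identity on them. On the piece $F^i/F^{i+1}$ both differentials are multiplication by $r^i-1$, and the map is multiplication by $c_i$. If $\ell-1$ divides $i$, then $c_i$ is a unit. If not, then $r^i-1$ is a unit and both complexes are acyclic.

Hence $\rho$ induces an isomorphism between the cokernels of the two differentials. The class of $\rho(y)$ in the second cokernel is trivial, so the class of $y$ in the first one is zero.
\end{proof}

\section{Spinor Thom classes and the kernel of the $J$-homomorphism}\label{sec:main}

We need the motivic form of Bott's formula for the action of $\psi^r$ on a Thom class. We realize the Thom class on a smooth variety, where Adams operations can be computed by characters. The construction is modelled on that of Atiyah, Bott and Shapiro \cite{ABS}.

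\begin{lemma}\label{lem:thom}
Let $r=r_\ell$. Let $E$ be a vector bundle over $X$ of rank $n=4m>0$ such that $\det E$ is a square in $\Pic X$. Then $\KO^{0,0}(\Th(E))$ is a free $\GW(X)$-module of rank one, and it has a generator $\tau$ that satisfies
\[
\psi^r\tau=r^n\,\rho(\hyp(E)-2n)\,\tau
\]
after localization at $\ell$.
\end{lemma}
\begin{proof}
Put $G=\Spin_{2n}$ and $G'=\Spin_{2n+1}$. A square root of $\det E$ lifts the structure group of $E$ to $\SLc_n=\{(g,t):\det g=t^2\}$, and the resulting torsor is Zariski locally trivial \cite[Section~2]{An20}. The hyperbolic homomorphism $\mathrm{GL}_n\to\SO_{2n}$ lifts to $\SLc_n\to G$. So $\hyp(E)$ is associated with a Zariski locally trivial $G$-torsor $P$. Consider the $X$-scheme
\[
S=Q(\langle1\rangle\perp\hyp(E))=P\times^G(G'/G)
\]
and its section $e$ given by the unit vector of $\langle1\rangle$. Since $M(\langle1\rangle)\simeq\one_X[1]$, Lemma~\ref{lem:hyperbolic} shows that the suspension spectrum of the pointed $X$-scheme $(S,e)$ is $\Th(E)$. Therefore $\KO^{0,0}(\Th(E))$ is the kernel of $e^*\colon\GW(S)\to\GW(X)$. As $\psi^r$ is a stable operation, this identification respects it.

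There are two $G$-torsors over $S$: the pullback $P_0$ of $P$, and $P_1=P\times^GG'$. They are isomorphic along $e$, and they induce the same $G'$-torsor. Let $\Delta^\pm$ be the half-spin representations of $G$. Since $8\mid2n$, all the representations of $G$ and of $G'$ are orthogonal. Put
\[
\tau=\Delta^+(P_1)-\Delta^+(P_0)\in\ker e^*.
\]
Over an open subset of $X$ on which $P$ is trivial, $\tau$ is pulled back from the reduced class of the bundle $G'\times^G\Delta^+$ on $G'/G=Q_{2n}$. This class generates $\widetilde{\KO}{}^{\mathrm{top}}(S^{2n})$ by \cite{ABS}, so it is $\pm\beta_n$. Thus the multiplication by $\tau$ is locally the periodicity isomorphism of $\KO^{*,*}$. By the Mayer--Vietoris argument for locally standard classes \cite[Section~3]{An20}, it is an isomorphism $\KO^{*,*}(X)\to\KO^{*,*}(\Th(E))$.

The character of $\Delta^+-\Delta^-$ is $\prod_i(t_i^{1/2}-t_i^{-1/2})$. Hence $\psi^r(\Delta^+-\Delta^-)=\theta^r\cdot(\Delta^+-\Delta^-)$, that is,
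\[
\psi^r\Delta^+-\theta^r\Delta^+=\psi^r\Delta^--\theta^r\Delta^-.
\]
The Weyl group of $G'$ is generated by that of $G$ and by the substitution $t_1\mapsto t_1^{-1}$. This substitution exchanges the two sides of the last equality. So their common value is the restriction of an element $a\in\mathrm R(G')=\RO(G')$. Since $\theta^r$ is invariant under the same substitution, it also comes from $\RO(G')$. Consequently $a(P_1)=a(P_0)$ and $\theta^r(P_1)=\theta^r(P_0)=\theta^r(\hyp(E))$. Evaluating the identity $\psi^r\Delta^+=a+\theta^r\Delta^+$ on $P_1$ and on $P_0$ and subtracting, we get $\psi^r\tau=\theta^r(\hyp(E))\,\tau$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex variety and $x\in\rK(X)$. For each prime $\ell$,
\[
x\in N_\ell(X)\iff\hyp(x)\in(\psi^{r_\ell}-1)\,\GW(X)\loc.
\]
One has $\Th(x)\simeq\one_X$ if and only if this holds for all $\ell$.
\end{theorem}
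\begin{proof}
The last assertion is Lemma~\ref{lem:degree}(2), and the implication from right to left is Theorem~\ref{thm:adams}. Let $x\in N_\ell(X)$ and put $r=r_\ell$. We may assume that $X$ is affine and that $x=E-n$, where $E$ is a vector bundle of rank $n=4m>0$.

We may also assume that $\det E$ is a square. For odd $\ell$ it suffices to replace $x$ with $2x$. For $\ell=2$ this is automatic. Indeed, a $2$-local trivialization of $\Th(x)$ identifies its Thom class in mod~$2$ motivic cohomology with $1$, so $\mathrm{Sq}^2$ annihilates this class. On the other hand, $\mathrm{Sq}^2$ multiplies the Thom class by $c_1(E)$ \cite[Section~14]{Vo03}. Hence $c_1(E)=0$ in $H^{2,1}(X,\Z/2)=\Pic(X)/2$.

Let $\tau$ and $\tau_0$ be the generators given by Lemma~\ref{lem:thom} for $E$ and for the trivial bundle of rank $n$. An $\ell$-local equivalence between the two Thom spectra in $\SH(X)$ induces a $\GW(X)\loc$-linear isomorphism of their localized groups $\KO^{0,0}$. This isomorphism commutes with the stable operation $\psi^r$. It takes $\tau_0$ to $u\tau$ for a unit $u\in\GW(X)\loc$. Since $\psi^r\tau_0=r^n\tau_0$, we get
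\[
r^nu\,\tau=\psi^r(u\tau)=r^n\,\psi^r(u)\,\rho(\hyp(x))\,\tau.
\]
So $\rho(\hyp(x))=u/\psi^ru$, and Theorem~\ref{thm:cannibal} applies to $\hyp(x)\in A(X)$.
\end{proof}

\begin{corollary}\label{cor:structure}
Let $X$ be a smooth complex variety of dimension $d$. Then
\[
J(X)\cong\operatorname{im}\Bigl(\rK(X)\xrightarrow{\hyp}\GW(X)_{(2)}/(\psi^3-1)\Bigr)\ \oplus\bigoplus_{2<\ell\le d+1}\rK(X)\loc/(\psi^{r_\ell}-1).
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main} the first summand is $\rK(X)/N_2(X)$. By Lemmas~\ref{lem:generic} and~\ref{lem:scalars} it is annihilated by a power of $2$.

Let $\ell$ be odd, $r=r_\ell$ and $C=\rK(X)\loc/(\psi^r-1)$. On the $i$-th graded piece of the filtration of $\rK(X)$ by codimension of support, $\psi^r$ acts as $r^i$ and the duality acts as $(-1)^i$. Only the pieces with $1\le i\le d$ and $i$ divisible by $\ell-1$ contribute to $C$. So $C$ is annihilated by a power of $\ell$, and it vanishes for $\ell>d+1$. Moreover, the duality is a unipotent involution of $C$, hence the identity.

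If $x\in N_\ell(X)$, then forgetting the forms in Theorem~\ref{thm:main} gives $x+x^\vee=0$ in $C$. So $x=0$ in $C$. Conversely, if $x=0$ in $C$, then $x\in N_\ell(X)$ because $\hyp$ commutes with $\psi^r$. Thus $\rK(X)/N_\ell(X)=C$.

Finally, $J(X)=\rK(X)/\bigcap_\ell N_\ell(X)$ embeds in the direct sum of these finitely many quotients and surjects onto each of them. Their exponents are pairwise coprime, so the embedding is onto.
\end{proof}

\begin{corollary}\label{cor:cellular}
Let $X$ be a smooth complex variety with a filtration by closed subsets whose successive differences are disjoint unions of affine spaces. Let $E$ and $F$ be vector bundles of the same rank over $X$. Then $\Th(E)\simeq\Th(F)$ in $\SH(X)$ if and only if the sphere bundles of $E$ and $F$ over $X(\C)$ are stably fibre homotopy equivalent.
\end{corollary}
\begin{proof}
By \cite{Zi11} the comparison map $\GW(X)\to\KOt(X(\C))$ is an isomorphism. It commutes with the Adams operations and takes $\hyp(E)$ to the real bundle underlying $E$. By \cite{Ad} and \cite{Qu71}, a real class of rank zero over a connected finite complex is stably fibre homotopy trivial if and only if it lies in the image of $\psi^{r_\ell}-1$ on $\KOt\loc$ for every $\ell$. This is the condition of Theorem~\ref{thm:main}.
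\end{proof}

\begin{remark}
For a general $X$ the group $J(X)$ is not topological. If $\dim X\le3$, then only the second graded piece of $\rK(X)$ contributes at odd primes, and Corollary~\ref{cor:structure} gives $J(X)[1/2]\cong\mathrm{CH}^2(X)/3$. By \cite{To16} this group is infinite for a very general principally polarized abelian threefold, whereas the topological $J$-group is finite.
\end{remark}

\begin{remark}\label{rem:spheres}
The quadrics $Q_6$ and $Q_8$ show that hermitian $\mathrm K$-theory cannot be replaced with $\mathrm K_0$ in Theorem~\ref{thm:main}. For both of them $\rK\cong\Z$. The classes $r^N(\psi^r-1)x$ with $N\gg0$ lie in $2\Z$ for $Q_6$ and in $240\Z$ for $Q_8$. On the other hand, $\widetilde{\GW}(Q_6)=0$, so $J(Q_6)=0$. For $Q_8$ the map $\hyp$ takes a generator to $\pm2\beta_4$, so $J(Q_8)\cong\Z/120$. The missing relation comes from $(\psi^3-1)\beta_4=80\beta_4$, and the class $\beta_4$ is not hyperbolic.
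\end{remark}

\end{document}
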